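# Nearly Gate-Optimal Hamiltonian Simulation for Translationally Invariant Systems via Classical Pre-Processing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $m^{o(1)}$, how many nearest-neighbour gates are needed to simulate translationally invariant spin lattices. Here $m=\lceil\log_2(NT/\epsilon)\rceil$ for $N$ spins, time $T$ and error $\epsilon$. On a sufficiently large $D$-dimensional lattice, every such finite-range Hamiltonian can be simulated with $N(T+m^{1/(D+1)})\,m^{o(1)}$ gates, with periodic or open boundaries. The XX model requires $\Omega\big(N(T+(m/\log m)^{1/(D+1)})\big)$ gates. At fixed time and error, the cost per spin is thus $(\log N)^{1/2+o(1)}$ on a chain and $(\log N)^{1/3+o(1)}$ on a square lattice, compared with $O(\log N)$ for the best previous algorithm. In the worst case, no choice of angles lets a brickwall circuit reach this scaling. Our circuits are glued from a few blocks, which a classical pre-processor determines.

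## 1 Introduction

Following the dynamics of a spin lattice is one of the tasks for which quantum computers were proposed. For a Hamiltonian $H$ on $N$ spins, one has to approximate

$$U_{\rm ex}=\exp(-iHT)$$

to error $\epsilon$ with gates between neighbouring qubits. If each gate has fidelity $p_g$, then $G$ gates have fidelity about $p_g^G$, which makes $G$ a central measure of cost. We write $D$ for the lattice dimension and $m=\lceil\log_2(NT/\epsilon)\rceil$.

Trotter–Suzuki formulas of order $p$ use $O(NT(NT/\epsilon)^{1/p})$ gates [2–4]. Haah, Hastings, Kothari and Low reduced this to $NT\,{\rm poly}(m)$ by cutting the lattice into blocks [5]. The best published bounds known to us are

$$G=O(NTm)\quad[6],\qquad G=O\big(N(Tm^\delta+m\log m)\big)\ \text{ for every }\delta>0\quad[7].$$

Without ancillas, $O(NTm^2\log^2m)$ gates suffice [8]. At fixed time, all of these bounds allow at least of order $m$ gates per site.

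For translationally invariant systems, Mansuroglu et al. [1] proposed to move part of the work to a classical computer. They optimize a Trotter-like circuit on a few spins and glue it into larger circuits, and they observe errors orders of magnitude below those of Trotterization. Later work gave guarantees for this upscaling [9], more general brickwall ansätze [10], and initializations aimed at $NT\,{\rm poly}(m)$ gates [11].

Brickwall circuits face a barrier, however. At fixed time and small fixed error, the XXZ model requires depth $\Omega(\log N/\log\log N)$ [6]. A circuit whose layers each act on a constant fraction of the spins therefore needs $\Omega(N\log N/\log\log N)$ gates, however well it is optimized.

In this work we pass this barrier and find the optimal exponent of $m$. We keep the strategy of [1], classical pre-processing followed by gluing. In place of a search over angles, we use an explicit correction of the Trotter error.

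Several ingredients are borrowed. Correcting a product formula by a linear combination of unitaries is due to Zeng et al. [12], and we start from the local, interleaved form used by Shen et al. [6]. Extrapolation in a step size underlies multiproduct formulas [13]. The choice of a lightly used cut comes from area-law proofs [14]. It has led to matrix product approximations of $U_{\rm ex}$ on chains with bond dimension $\exp\tilde O(T+\sqrt{T\log N})$ [15], and Schmidt tails of quantum dynamics are studied further in [16]. These are bounds on tensors, and compiling such a tensor generically takes exponentially more gates than we use. Our main new step is a recursive circuit for the correction, in the spirit of oblivious simulation [17] and space-time tiling [18] of classical machines.

## 2 Main Results

Consider $N=L^D$ spins-$\frac12$ on a cubic lattice with periodic or open boundaries. The Hamiltonian $H$ is the sum of all translates of finitely many fixed Hermitian operators of finite range. For a region $Y$, the operator $H_Y$ keeps the terms supported in $Y$.

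Each site holds its spin and one ancilla qubit. A gate is an arbitrary two-qubit unitary within a site or between adjacent sites. A circuit $V$ has error $\epsilon$ if $\|V\iota-\iota U_{\rm ex}\|\le\epsilon$, where $\iota$ appends the ancillas in the state $|0\rangle$. Throughout, we assume

$$T\ge1,\qquad \epsilon\le\tfrac14,\qquad L\ge m^{10}.$$

On large lattices, the last condition holds whenever $T$ and $1/\epsilon$ are polynomial in $N$.

**Theorem 1.** *For every $H$ and every $\delta>0$ there is a constant $C$ such that $U_{\rm ex}$ has a circuit of error $\epsilon$ with*

$$G\le C\,N\big(T+m^{1/(D+1)}\big)\,m^{\delta}$$

*gates. It consists of translated copies of $O(1)$ block circuits and their inverses, each with ${\rm poly}(m)$ gates.*

At fixed time this improves on [6, 7] by a factor $m^{D/(D+1)-\delta}$. The improvement stays polynomial in $m$ as long as $T\le m^{1-\Omega(1)}$. Apart from the factor $m^\delta$, no further improvement is possible.

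**Theorem 2.** *Let $H=\frac12\sum_x(X_xX_{x+e_1}+Y_xY_{x+e_1})$. There are constants $c,m_0>0$ such that for $m\ge m_0$ and $T\le cL$, every circuit of error $\epsilon$ has*

$$G\ge c\,N\big(T+(m/\log m)^{1/(D+1)}\big).$$

*This holds even with arbitrarily many ancillas per site and free gates within a site.*

The exponent has a simple origin. At the required precision, a block contains only $O(m)$ local Trotter errors. We show that, wherever they occur, they can be processed in space-time tiles of side $O(m^{1/(D+1)})$. Conversely, a cube of nearly this side becomes entangled with its surroundings at full rank.

We use the Lieb–Robinson bound in the following standard form [5, 19]. Let $H'$ and $H''$ be sums of terms of $H$ that agree within distance $\ell$ of a set $A$. For $O$ supported on $A$,

$$\|e^{iH't}Oe^{-iH't}-e^{iH''t}Oe^{-iH''t}\|\le C|A|\,\|O\|\,e^{v|t|-\ell/\xi},\tag{1}$$

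where $C,v,\xi$ depend only on $H$.

## 3 Classical Pre-Processing

Fix an integer $\kappa$, which will be large in terms of $\delta$. Constants $C$ may depend on $H$ and $\kappa$, and we take $m$ sufficiently large. This loses nothing, since bounded $m$ means bounded $N$, where exact synthesis has bounded cost. Set

$$K=6m,\qquad \ell=m^9,\qquad \Delta=T/\lceil Tm^{1/\kappa}\rceil .$$

A *block* is a box $X$ with side lengths between $\ell$ and $8\ell$. In this section and the next, we simulate $H_X$ for $r$ steps of length $\Delta$.

Colour the terms of $H_X$ by their kind and their position modulo a fixed period, so that terms of one colour have disjoint supports. Let $S(t)$ be the Suzuki formula of order $p$ for this splitting [2]. It has a constant number $\Upsilon$ of gate layers and satisfies $S(t)=e^{-iH_Xt}+O(t^{p+1})$. The constant $p$ is fixed in Section 4.4. Differentiating $S(t)^\dagger e^{-iH_Xt}$ gives

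$$e^{-iH_X\Delta}=S(\Delta)\,\mathcal T\exp\Big(-i\int_0^\Delta E(t)\,dt\Big),\qquad E=S^\dagger H_XS-iS^\dagger\partial_tS,\tag{2}$$

with $E(t)=O(t^p)$.

The operator $E(t)$ is a sum of local terms conjugated by at most $\Upsilon$ layers. Expand it in Pauli strings, $E(t)=\sum_Pe_P(t)P$. The identity coefficient is constant in $t$ and hence zero. There is a constant $R\ge1$ such that every string and every gate is supported in $x+\{0,\dots,R\}^D$, where the *anchor* $x$ is the coordinatewise minimum of the support.

Each $e_P$ is a finite sum of exponentials $e^{i\omega t}$ with real $\omega$, and it vanishes to order $p$ at zero. Taylor's formula therefore gives, for $0\le t\le1$,

$$-i\Delta\,e_P(\Delta t)=\Delta^{p+1}\sum_\omega\gamma_{P,\omega}\int_0^t(t-u)^{p-1}e^{i\omega\Delta u}\,du .\tag{3}$$

A *type* $\alpha$ records the shape of $P$, a frequency $\omega_\alpha$ and its coefficient $\gamma_\alpha$. By translational invariance there are only constantly many types. Which of them occur at $x$ depends only on $x$ modulo the period and on nearby faces of $X$.

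Number the layers of the $r$ steps by $l$. Each step consists of one empty layer, reserved for errors, followed by the $\Upsilon$ layers of $S(\Delta)$. For an integer $M$, an *event* is a tuple $e=(l,f,x,\alpha,f')$. Here $l$ is a reserved layer, $\alpha$ occurs at $x$, and $0\le f'<f<M$. The event carries its Pauli string and the weight

$$w_M(e)=\gamma_\alpha\Delta^{p+1}M^{-p-1}(f-f')^{p-1}e^{i\omega_\alpha\Delta f'/M}.$$

Events are ordered lexicographically, and a *pattern* $\pi$ is a set of events. Let $w_M(\pi)$ be the product of their weights. Let $O(\pi)$ be the circuit $S(\Delta)^r$ with their Pauli strings inserted in order into the reserved layers.

**Lemma 3.** *Suppose that $|\omega_\alpha|\Delta\le1$ for all $\alpha$ and that $\Omega:=r\Delta^{p+1}\sum_{x,\alpha}|\gamma_\alpha|\le\frac12$. Put $M_0=8K^2(K+p+1)^2$. There are real numbers $c_M$, for $M_0\le M\le M_0^2$, with $\sum_M|c_M|\le\frac43$ such that*

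$$U_{\rm pre}=\sum_Mc_M\sum_{|\pi|\le K}w_M(\pi)\,O(\pi)\tag{4}$$

*is within $6\cdot2^{-K}$ of $e^{-iH_Xr\Delta}$.*

The proof is in Appendix A. The $c_M$ solve a linear program of size ${\rm poly}(m)$, and the list of types depends only on $H$ and $p$. No optimization over circuits is involved.

We will use a factorization of the weights. Let $\hat M$ be the least power of two with $\hat M\ge M$, and put $\varphi(e)=((f-f')/\hat M)^{p-1}$. Then

$$w_M(\pi)=\varphi(\pi)\prod_\alpha g_{M,\alpha}^{\,n_\alpha}\,z_{M,\alpha}^{\,\mu_\alpha},\qquad |g_{M,\alpha}|\le C\Delta^{p+1},\quad |z_{M,\alpha}|=1.\tag{5}$$

Here $\varphi(\pi)=\prod_{e\in\pi}\varphi(e)$, the number of events of type $\alpha$ is $n_\alpha$, and the sum of their values $f'$ is $\mu_\alpha$.

## 4 Upscaling Tile Size

We now implement (4). Put

$$q=\big\lceil(DRK)^{1/(\kappa(D+1))}\big\rceil,\qquad \sigma_k=q^k\quad(0\le k\le\kappa),$$

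so that $DRK\le\sigma_\kappa^{D+1}\le Cm$. Assume that the number of layers satisfies $r(\Upsilon+1)\le\sigma_\kappa$. The symbol $\Lambda$ denotes a factor $Cq^{c}(\log m)^C$, where $c$ depends on $D$ only. Its value may change from line to line.

Our budget is $\Lambda\sigma_\kappa$ gates per site, too little to carry a whole pattern across the block. Each level of a recursion will therefore specify only the events on the boundaries of its tiles, together with a few others.

### 4.1 Postselected Routines

A *routine* is a circuit of two-qubit gates and projections of single ancillas onto $|0\rangle$. The projections are removed in Section 4.4. A gate between qubits at distance $\rho$ costs $O(\rho)$ nearest-neighbour gates. Classical data are stored in *words* of $b=O(\log m)$ bits. An event occupies one nonzero word, and the encoding preserves the order of events. We use three operations.

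*Computing.* Sorting, scanning and wordwise arithmetic on $n$ words take $n\,{\rm polylog}(m)$ reversible gates and ancillas [20]. Cyclically shifting an array of qubits by a stored amount has the same cost. A condition is enforced by computing a flag and projecting it.

*Damping.* For a fixed $|\zeta|\le1$ and a stored integer $u\ge0$, we can multiply the amplitude by $\zeta^u$. For each bit of $u$, apply a controlled rotation to an ancilla and project it. We can also multiply by a stored fraction $u/2^\beta\le1$. Prepare a uniform superposition over $0\le v<2^\beta$, enforce $v<u$, undo the preparation and project.

*Guessing.* For a small $\theta>0$, prepare a word in the state

$$Z^{-1/2}\Big(|0\rangle+\sqrt\theta\sum_{v\ne0}|v\rangle\Big),\qquad Z=1+\theta(2^b-1).$$

This takes ${\rm poly}(b)$ gates. Use the word only as a control, then *release* it by undoing the preparation and projecting onto zero. The result is the sum of the controlled operations over all $v$, with weight $1/Z$ for $v=0$ and $\theta/Z$ otherwise. Only nonzero words cost a factor $\theta$, and we will pay for them with the small weights of the events.

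### 4.2 Tiles

Split $O(\pi)$ into *factors*, which are the Trotter gates and the single-qubit Paulis of the events. The *time* of a factor is its gate layer or its event, in the order of Section 3. A factor in layer $l$, with anchor or qubit $x$, has the *position*

$$y=x+Rl\,(1,\dots,1).$$

Define $y(e)$ in the same way from the anchor of an event $e$. Its *footprint* $y(e)+\{0,\dots,R\}^D$ contains the positions of all its factors.

For a box $Q$ of positions and a time interval $I$, let $O_{Q,I}(\pi)$ be the time-ordered product of the factors in $Q\times I$.

**Lemma 4.** *Cut $Q$ into cells by a rectangular grid. For each cell separately, cut $I$ into intervals. Then $O_{Q,I}(\pi)$ is the product of the operators $O_{Q',I'}(\pi)$ of the resulting tiles, applied with the cells in lexicographic order and, within a cell, in time order.*

*Proof.* Consider two factors that share a qubit. If they lie in different layers, their values of $x$ differ by at most $R$ in each coordinate. Every coordinate of the later position is then at least that of the earlier one. If they lie in the same layer, they are Paulis on the same qubit and have the same position. In both cases the later factor lies in the same cell or in a later one. The new order thus only exchanges commuting factors. ∎

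We use cubic grids of spacing $\sigma$ and offset $a(1,\dots,1)$, with $0\le a<\sigma$. An event *crosses* the grid if its footprint meets more than one cell. For a pattern $\pi$, let ${\rm cr}(a)$ count the pairs $(e,i)$ with $e\in\pi$, $1\le i\le D$ and $y_i(e)\in\{a-R,\dots,a-1\}$ modulo $\sigma$. This is an upper bound on the number of crossing events, and $\sum_a{\rm cr}(a)\le DR|\pi|$.

We always choose the smallest $a$ that minimizes ${\rm cr}(a)$. Then

$$\#\{\text{crossing events}\}\le DR|\pi|/\sigma.\tag{6}$$

This offset is determined by the $D$ histograms of the coordinates $y_i(e)$ modulo $\sigma$.

The *summary* $\chi(\pi)$ of a pattern in $Q$ lists the number of events at each position of $Q$, together with all $n_\alpha$ and $\mu_\alpha$. It is additive over disjoint patterns, determines the offset, and has at most $3|\pi|$ nonzero words.

### 4.3 Recursion

A *task of level $k$* is a tuple $(Q,I,F,\chi)$ with the following properties.

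- $Q$ is a box with sides at most $\sigma_k$.
- $I$ is a time interval that spans at most $\sigma_k$ layers.
- $F$ is a list of at most $\sigma_k^D$ events in $I$, which have been fixed at higher levels.
- $\chi$ is a proposed summary whose position counts add up to $n\le\sigma_k^{D+1}$.

The operator of the task is

$$V(Q,I,F,\chi)=\sum_\pi\varphi(\pi)\,O_{Q,I}(\pi\cup F).\tag{7}$$

The sum runs over all patterns disjoint from $F$ that lie in $I$, have their footprints in $Q$, and satisfy $\chi(\pi)=\chi$. The operator acts within a cube of spins of side $(R+1)\sigma_k$. We call this cube the *window*; it is easily computed from $Q$ and $I$.

**Lemma 5.** *For each $k\le\kappa$ there is a single routine that handles all tasks of level $k$. Given $M$ and the task in read-only registers, and the window in a data register, it applies*

$$Z^{-W_k}\,\theta^{3kn}\,V(Q,I,F,\chi).$$

*Here $W_k\le Cq\sigma_k^{D+1}$ is the fixed number of words that it guesses. The routine fits into a cube of ancillas of side $\Lambda\sigma_k$ and costs $\Lambda\sigma_k^{D+1}$ nearest-neighbour gates.*

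*Proof.* At level zero no footprint fits into $Q$. The routine enforces $\chi=0$ and applies the Trotter gate or the Pauli factor of $F$ in $Q\times I$, if there is one. By translational invariance, this operation is selected from a list of constant length.

Now let $k\ge1$ and $\sigma=\sigma_{k-1}$. The summary $\chi$ determines an offset, which cuts $Q$ into at most $(q+1)^D$ cells.

*Plans.* A *plan* consists of a list $B$ of events and summaries $\chi_1,\chi_2,\dots$ with event counts $n_1,n_2,\dots$. Members of $B$ that do not cross the grid are called *marks*, and each mark belongs to one cell. For each cell, cut $I$

- immediately after each mark of the cell,
- immediately after every $\sigma^D$-th event of $F\cup B$ whose footprint meets the cell,
- at the end of every $\sigma$-th layer.

List the resulting tiles $(Q_j,I_j)$ in the order of Lemma 4. Let $F_j$ contain the events of $F\cup B$ that lie in $I_j$ and whose footprints meet $Q_j$. The plan is *valid* if the following conditions hold.

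1. $B$ is an increasing list of events that lie in $I$, are not in $F$, and have their footprints in $Q$.
2. Each $\chi_j$ is a proposed summary on $Q_j$, and $\chi=\chi(B)+\sum_j\chi_j$.
3. In each cell, the $n_j$ add up to exactly $\sigma^{D+1}$ from the start to the first mark, and from each mark to the next. Over the remaining tiles of the cell, they add up to at most $\sigma^{D+1}$.
4. Unused words are zero, and at most $3n$ words of the plan are nonzero.

For a valid plan, each $(Q_j,I_j,F_j,\chi_j)$ is a task of level $k-1$.

*Size of a plan.* By (6) and condition 2, at most $DRn/\sigma$ members of $B$ cross the grid. By condition 3, there are at most $n/\sigma^{D+1}\le q^{D+1}$ marks. Hence

$$|B|\le(DR+1)q^{D+1}\sigma^D.$$

A footprint meets at most $(R+1)^D$ cells, and $|F|\le q^D\sigma^D$. The three kinds of cuts therefore number at most

$$q^{D+1},\qquad (R+1)^D(DR+2)q^{D+1},\qquad q(q+1)^D.$$

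So there are at most $\nu=Cq^{D+1}$ tiles, and every valid plan fits into $Cq\sigma_k^D$ words.

*Each pattern has exactly one plan.* Take a pattern $\pi$ from (7). Put its crossing events into $B$. In each cell, list the other events in time order and add every $(\sigma^{D+1}+1)$-th one to $B$. The remaining events split into patterns $\pi_j$, one per tile. With $\chi_j=\chi(\pi_j)$, this gives a valid plan. Its number of nonzero words is at most $|B|+3(n-|B|)\le3n$.

Conversely, take a valid plan and one pattern $\pi_j$ from the sum (7) of each subtask. An event of $\pi_j$ cannot belong to $F\cup B$, since it would then belong to $F_j$. Thus $\pi=B\cup\bigcup_j\pi_j$ is a disjoint union, avoids $F$, and has summary $\chi$. Its crossing events are exactly those in $B$. Condition 3 forces the marks to be those selected above. The two constructions are therefore inverse to each other.

Every factor of $\pi\cup F$ in a tile belongs to $\pi_j\cup F_j$. Lemma 4 now gives

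$$V(Q,I,F,\chi)=\sum_{\text{valid plans}}\varphi(B)\prod_jV(Q_j,I_j,F_j,\chi_j),\tag{8}$$

where the operators are applied in the order of the tiles.

*The routine.* Guess a plan and enforce its validity. If it has $z$ nonzero words, damp by

$$\varphi(B)\,\theta^{\,3kn-3(k-1)(n-|B|)-z}.$$

The exponent is nonnegative by condition 4. For $j=1,\dots,\nu$, do the following:

1. Compute the $j$-th subtask, using an empty task if there is no $j$-th tile.
2. Shift the data register cyclically and swap the subtask's window into the data register of level $k-1$.
3. Run the routine of level $k-1$.
4. Undo the swaps, the shift and the computation.

Finally, release the plan. Guessing contributes $\theta^z$ and the subtasks contribute $\theta^{3(k-1)(n-|B|)}$. The total is $\theta^{3kn}$ for every term of (8), as required. Moreover, $W_k\le\nu W_{k-1}+Cq\sigma_k^D$.

*Cost.* Outside its subroutine calls, level $k$ sorts and scans $O(q\sigma_k^D)$ words $q^{O(D)}$ times and shifts its window $O(\nu)$ times. This takes $\Lambda\sigma_k^D$ gates and ancillas. Place the workspaces in nested cubes of side $\Lambda\sigma_k$ with a common corner. All calls to a given level reuse the same workspace. The nearest-neighbour cost $G_k$ then obeys

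$$G_k\le Cq^{D+1}G_{k-1}+\Lambda\sigma_k^{D+1}.$$

Dividing by $\sigma_k^{D+1}$ gives $G_k/\sigma_k^{D+1}\le C\,G_{k-1}/\sigma_{k-1}^{D+1}+\Lambda$. There are only $\kappa$ levels, so the bounds on $G_k$ and $W_k$ follow. ∎

### 4.4 A Full Block

**Proposition 6.** *For sufficiently large $\kappa$ and a suitable constant $p$, the evolution $e^{-iH_Xr\Delta}$ has a unitary circuit inside $X$ with error $C2^{-K/2}$ and $\Lambda\sigma_\kappa|X|$ gates.*

*Proof.* Write $\sigma=\sigma_\kappa$ and $\eta=3\kappa+D+5$. We cannot store the number of events at every position of the block. We use instead the *short summary* $\bar\chi$, which consists of the $D$ histograms modulo $\sigma$ and all $n_\alpha,\mu_\alpha$. For $n$ events, it has at most $(D+2)n$ nonzero words.

To *pad a guess to $\theta^u$* means to enforce that its number $z$ of nonzero words is at most $u$, and to damp by $\theta^{u-z}$. The block routine is as follows.

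1. Prepare a register for $M$ with amplitudes proportional to $\sqrt{|c_M|}$, and apply the sign of $c_M$.
2. Guess $\bar\chi$, enforce $n:=\sum_\alpha n_\alpha\le K$, and pad to $\theta^{(D+2)n}$. Compute the offset for spacing $\sigma$.
3. Guess an increasing list $B$ of at most $\sigma^D$ crossing events, with unused words zero. Pad to $\theta^{(3\kappa+3)|B|}$ and damp by $\varphi(B)$. Write $\bar\chi-\bar\chi(B)$ into a tally register that is long enough never to overflow.
4. Visit the cells $Q_j$ in lexicographic order. For each, guess a summary $\chi_j$ with $n_j\le K$ and pad to $\theta^{3n_j}$. Subtract the corresponding short summary from the tally. Run the level-$\kappa$ routine on $Q_j$, the entire time interval, the events of $B$ whose footprints meet $Q_j$, and $\chi_j$. Then release $\chi_j$.
5. Project the tally onto zero and damp by $\prod_\alpha(g_{M,\alpha}\theta^{-\eta})^{n_\alpha}z_{M,\alpha}^{\mu_\alpha}$. Uncompute the offset and release $B$ and $\bar\chi$. Undo the preparation of $M$ and project that register onto zero.

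The tally forces $\bar\chi$ to be the true short summary, so each pattern occurs only with its own offset. By (6), a pattern with at most $K$ events has at most $DRK/\sigma\le\sigma^D$ crossing events. Each such pattern therefore occurs exactly once. Before step 5 it has collected the factor $\theta^{\eta n}\varphi(\pi)$. By (5) and Lemmas 4 and 5, the routine applies

$$\frac{U_{\rm pre}}{Z^W\sum_M|c_M|},\tag{9}$$

where $W$ is the total number of guessed words.

*Choice of parameters.* There are $O(\ell^D)$ cells, and $W_\kappa\le Cm^2$. Hence $W\le m^{9D+3}$ for large $m$. Since $M\le Cm^8$, events and entries of summaries fit into words with $2^b\le m^{9D+17}$. The order $p$ enters these estimates only through constants, so it does not affect the two exponents. We may therefore first put

$$\theta=m^{-18D-21}$$

and then choose an even $p$ with $p>\kappa\eta(18D+21)$.

For large $m$, this gives $Z^W\le e^{1/m}\le\frac32$. It also gives $|g_{M,\alpha}|\le\theta^\eta$, so the damping in step 5 is allowed, and the hypotheses of Lemma 3 hold. The denominator of (9) is at most 2. One more damping makes it exactly 2.

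*Cost.* All workspaces together form a *processor*, a cube of ancillas of side $\rho=\Lambda\sigma$. For large $\kappa$ it fits inside $X$. We run through a fixed array of $O(|X|/\sigma^D)$ cell indices that covers all positions for every offset. As the offset varies, the window of a given cell stays in a fixed cube of side $O(\sigma)$. We move the processor to this cube, swap its spins in, and swap them back after the call.

Moving the processor by one site costs $O(\rho^D)$ swaps. Its path, including the return to the start, has length $O(\sigma)$ per cell on average. Each cell thus costs $\Lambda\sigma^{D+1}$ gates in total.

Steps 1 and 5 use separate rotations for each of the $O(m^8)$ values of $M$. They cost $\Lambda\sigma m^8$ gates, which is at most $\Lambda\sigma|X|$.

*Removing the projections.* Give each level of the processor a counter with $O(\log m)$ bits, enough to count all projections of a run. Replace each projection by an increment of that counter, controlled on the qubit being $|1\rangle$ [21]. The counters end at zero exactly on the branch where every projection succeeded. This costs a polylogarithmic factor. It yields a unitary whose block on the zero state of the processor is $U_{\rm pre}/2$.

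One round of oblivious amplitude amplification [22] uses this unitary and its inverse three times in total, with two reflections on the processor. It turns the block into

$$\tfrac12\big(3U_{\rm pre}-U_{\rm pre}U_{\rm pre}^\dagger U_{\rm pre}\big).$$

By Lemma 3, this is within $C2^{-K}$ of the unitary $e^{-iH_Xr\Delta}$. The component in which the ancillas do not return to zero therefore has norm at most $C2^{-K/2}$. ∎

## 5 Upscaling System Size

### 5.1 Gluing Blocks

We glue blocks with the decomposition of [5], which we recall for times $\tau\le m$. Let $Y$ be the lattice, or a region obtained from earlier cuts in other directions. Cut $Y$ perpendicular to one axis into slabs of thickness $4\ell$, except for one slab of thickness between $4\ell$ and $8\ell$.

Write $H_Y=H_0+\sum_cV_c$, where $V_c$ contains the terms that cross the cut $c$. Let $Y_c$ be the region of thickness $2\ell$ centred on that cut. In the interaction picture of $H_0$, replace $e^{iH_0t}V_ce^{-iH_0t}$ by the evolution of $V_c$ under $H_{Y_c}-V_c$. The regions $Y_c$ are disjoint, so (1) gives

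$$\Big\|e^{-iH_Y\tau}-e^{-iH_0\tau}\prod_ce^{i(H_{Y_c}-V_c)\tau}e^{-iH_{Y_c}\tau}\Big\|\le C|Y|\,\tau\,e^{v\tau-\ell/\xi}.$$

Every factor is a product of forward or backward evolutions on slabs of thickness between $\ell$ and $8\ell$. Repeating this along all axes gives $3^D$ layers of block evolutions, with at most $4^D$ block shapes. The total error is at most $2^{-3m}$, because $\ell=m^9$ and $N\le2^m$. By translational invariance, congruent blocks use the same circuit. Backward evolutions use its inverse.

A periodic boundary is treated as one more cut. An open boundary needs no cut, since $H_X$ already omits the terms that leave $X$.

### 5.2 Gate Count

*Proof of Theorem 1.* Group the $\lceil Tm^{1/\kappa}\rceil$ time steps into runs of $\lfloor\sigma_\kappa/(\Upsilon+1)\rfloor$ steps, with possibly one shorter run. There are at most $C(1+Tm^{1/\kappa}/\sigma_\kappa)$ runs. Decompose each run into blocks and apply Proposition 6.

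The total error is at most $CNTm\,2^{-3m}$, which is below $\epsilon$ for large $m$. The gate count is at most

$$\Lambda\sigma_\kappa N\Big(1+\frac{Tm^{1/\kappa}}{\sigma_\kappa}\Big)\le\Lambda\,m^{1/\kappa}\,N\big(T+m^{1/(D+1)}\big).$$

Finally, $\Lambda m^{1/\kappa}\le Cm^{c'/\kappa}$, where $c'$ depends on $D$ only. Choose $\kappa\ge c'/\delta$. ∎

## 6 XX Model

We now prove Theorem 2. Its Hamiltonian consists of parallel XX chains, but a circuit may use the bonds in all directions. We start from the Néel state, in which the spin at $x$ points up exactly when $x_1$ is even. Appendix B proves the following.

**Lemma 7.** *On the infinite lattice, let $\rho$ be the reduced state of a cube of side $s$ at time $T\ge1$. Then*

$$\lambda_{\min}(\rho)\ge(4s)^{-3s^{D+1}}.$$

*If $s\ge2T$, then also $\lambda_{\max}(\rho)\le\exp(-s^{D-1}T/36)$.*

On the finite lattice, let $\Phi$ be the exactly evolved Néel state. Let $\Psi$ be the output of the circuit with all ancillas projected onto zero, so that $\|\Psi-\Phi\|\le\epsilon$. If $g_A$ gates connect a cube $A$ to its complement, then $\Psi$ has Schmidt rank at most $4^{g_A}$ across the boundary of $A$.

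For $s\le L/8$, consider the $s$ grids of spacing $s$ with diagonal offsets. Each has $\Omega(N/s^D)$ cubes in the central region of side $L/2$. A bond bounds such cubes for only one offset, so some offset satisfies $\sum_Ag_A\le2G/s$. At least half of its cubes then obey

$$g_A\le C_0\,(G/N)\,s^{D-1},\tag{10}$$

where $C_0$ depends on $D$ only.

### 6.1 Short Times

Let $T\le m$. Choose $s=\lfloor c_1(m/\log m)^{1/(D+1)}\rfloor$, with $c_1$ so small that the first bound of Lemma 7 is at least $\lambda:=2^{-m/8}$. Suppose that $C_0G/N<s/2$.

For each cube satisfying (10), the Schmidt rank of $\Psi$ is then below $2^{s^D}$. Hence some rank-one projector $P_A$ on $A$ annihilates $\Psi$. As in the depth bound of [6], we amplify this small discrepancy over many separated regions.

Put $\ell'=Cm$, with $C$ large. Since $L\ge m^{10}$, we can select $n_0\ge N^{1/2}$ of these cubes with disjoint $\ell'$-neighbourhoods. The projector $\Pi=\prod_A(1-P_A)$ fixes $\Psi$, so $\langle\Phi|\Pi|\Phi\rangle\ge1-\epsilon^2$.

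By (1), we may evolve each $P_A$ within its own neighbourhood. The expectation then factorizes, because the initial state is a product state. A second use of (1) compares each factor with the infinite lattice. Lemma 7 gives

$$\langle\Phi|\Pi|\Phi\rangle\le(1-\lambda)^{n_0}+2^{-3m}.$$

We have $n_0\lambda\ge N^{1/2}(\epsilon/2NT)^{1/8}\ge\epsilon$ and $2^{-m}\le\epsilon$. It follows that

$$\epsilon^2\ge1-e^{-\epsilon}-\epsilon^3\ge\epsilon/2-\epsilon^3,$$

which is false for $\epsilon\le\frac14$. Hence $G=\Omega\big(N(m/\log m)^{1/(D+1)}\big)$.

### 6.2 Long Times

Let $T\le cL$, with $c$ small, and put $s=\lceil2T\rceil$. Take one cube $A$ satisfying (10). Some projector $\Pi$ on $A$ of rank at most $4^{g_A}$ fixes $\Psi$. The cube is at distance $\Omega(L)$ from the boundary, so (1) and Lemma 7 give

$$1-\epsilon^2\le\langle\Phi|\Pi|\Phi\rangle\le4^{g_A}e^{-s^{D-1}T/36}+\tfrac14.$$

Together with (10), this yields $G=\Omega(NT)$ once $T$ exceeds a constant. For smaller $T$, the same bound follows from Section 6.1. For $T>m$, it dominates the bound of Section 6.1. This proves Theorem 2. ∎

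## 7 Conclusion

For translationally invariant lattices, the worst-case gate cost per spin is $T+m^{1/(D+1)}$, up to a factor $m^{o(1)}$. The optimum is reached by gluing classically determined blocks, with either kind of boundary. At fixed time it lies polynomially below the depth that the light cone enforces, so minimizing gates and minimizing depth are different problems.

The result is asymptotic. The Suzuki order and the constants are very large, and we claim no advantage at the system sizes studied in [1]. Blocks in one layer can run in parallel, but our bound on the depth is only $T\,{\rm poly}(m)$, which is worse than that of [6]. The saving therefore concerns gate errors and does not extend to errors on idle qubits. The construction also uses ancillas and continuously parametrized gates.

Translational invariance lets one processor serve every tile with the same hard-wired rotations. We do not know whether the same gate count is possible for arbitrary site-dependent couplings. It also remains open whether the factor $m^{o(1)}$ can be made polylogarithmic in $m$, and whether nearly optimal gate count and depth can be achieved together.

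## Appendix A: Extrapolation in the Time Grid

We prove Lemma 3. Expand every correction in (2) in its Dyson series and insert (3). Over all $r$ steps, the terms of order $n$ have total norm at most $\Omega^n/n!$. Dropping the orders above $K$ costs at most $2^{-K}$.

Next, replace every $e^{i\omega\Delta u}$ by its Taylor polynomial of degree $K$, and do the same in $w_M$. Each exponential changes by at most $2^{-K}$. The truncated Dyson series, and each inner sum of (4), thus changes by at most

$$e^{\Omega(1+2^{-K})}-e^\Omega\le2\cdot2^{-K}.$$

The modified inner sum is a polynomial in $1/M$. To see this, list the $n$ events of a pattern in increasing order and fix their labels $(l,x,\alpha)$. This fixes $O(\pi)$. The remaining constraints depend only on the relative order, including ties, of the $2n$ integers $f,f'$.

Fix this relative order and a monomial of degree $d'$ in these integers. By repeated summation of powers, its sum over $\{0,\dots,M-1\}$ is a polynomial in $M$ of degree at most $d'+2n$. The coefficient of $M^{d'+2n}$ is zero if there is a tie. Otherwise it is the corresponding ordered integral over $[0,1]^{2n}$. The weight multiplies this sum by $M^{-d'-2n}$.

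The modified inner sum therefore equals $\mathcal P(1/M)$, for an operator-valued polynomial $\mathcal P$ of degree at most $d=K(K+p+1)$. Its value $\mathcal P(0)$ is the modified Dyson series.

It remains to extrapolate to zero. Every point of $[0,1/M_0]$ is within $M_0^{-2}$ of a node $1/M$ with $M_0\le M\le M_0^2$. Let $h$ be a real polynomial of degree at most $d$. Markov's inequality on this interval gives $\|h'\|_\infty\le2d^2M_0\|h\|_\infty$. Since $M_0=8d^2$,

$$\|h\|_\infty\le\max_M|h(1/M)|+\tfrac14\|h\|_\infty .$$

Hence $|h(0)|\le\frac43\max_M|h(1/M)|$. By linear programming duality, there are $c_M$ with $\sum_M|c_M|\le\frac43$ and $h(0)=\sum_Mc_Mh(1/M)$ for all such $h$. The same identity holds for $\mathcal P$. The total error is at most $(1+2+\frac83)2^{-K}\le6\cdot2^{-K}$. ∎

## Appendix B: Entanglement Spectrum of the XX Chain

We prove Lemma 7. The cube contains $s^{D-1}$ independent chain segments, so it suffices to treat one interval $A=\{1,\dots,s\}$.

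The Jordan–Wigner transformation gives free fermions with single-particle Hamiltonian $h=\mathsf S+\mathsf S^\dagger$, where $\mathsf S$ is the unit shift. Put $t=2T$ and $u=e^{-ith}$. The operator $\Sigma=(-1)^x$ anticommutes with $h$, so the correlation matrix at time $T$ is

$$e^{-iTh}\,\frac{1+\Sigma}{2}\,e^{iTh}=\frac{1+u\Sigma}{2}.$$

Let $\Pi_A$ project onto $A$, and let $\varsigma_1,\dots,\varsigma_s$ be the singular values of $(1-\Pi_A)u\Pi_A$. The block of $u\Sigma$ on $A$ is Hermitian, with singular values $(1-\varsigma_j^2)^{1/2}$. The reduced state is Gaussian [23], so its eigenvalues are the products $\prod_j\frac12\big(1\pm(1-\varsigma_j^2)^{1/2}\big)$. Therefore

$$\lambda_{\min}\ge4^{-s}\prod_j\varsigma_j^2,\qquad \lambda_{\max}\le\exp\Big(-\frac14\sum_j\varsigma_j^2\Big).\tag{11}$$

Let $\hat x$ be the position operator and $J=i[h,\hat x]=i(\mathsf S^\dagger-\mathsf S)$. Since $J$ commutes with $h$, we have $u^\dagger\hat xu=\hat x+tJ$.

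*Smallest eigenvalue.* Put $P(x)=\prod_{k\in A}(x-k)$ and $A'=A+s$. The $s\times s$ matrix

$$\mathsf M=\Pi_{A'}P(\hat x+tJ)\Pi_A$$

is triangular, with diagonal entries of modulus $t^s$. Thus $|\det\mathsf M|=t^{s^2}$. Since $P$ vanishes on $A$, we also have

$$\mathsf M=\big[\Pi_{A'}u^\dagger P(\hat x)\big]\big[(1-\Pi_A)u\Pi_A\big].$$

The first bracket has norm $\|P(\hat x+tJ)\Pi_{A'}\|\le(3s+2t)^s$, because each of the $s$ linear factors acts on vectors supported in $[1,3s]$. Comparing determinants gives

$$\prod_j\varsigma_j\ge\Big(\frac t{3s+2t}\Big)^{s^2}\ge(4s)^{-s^2}.$$

By (11), $\lambda_{\min}\ge(4s)^{-3s^2}$ for one segment.

*Largest eigenvalue.* Let the random integer $n$ have the distribution $|\langle n|u|0\rangle|^2$. Counting the starting points from which a displacement $n$ leaves $A$ gives $\sum_j\varsigma_j^2=\mathbb E\min(|n|,s)$. Moreover,

$$\mathbb E\,n^2=\|(\hat x+tJ)|0\rangle\|^2=2t^2,\qquad \mathbb E\,n^4\le2t^2(1+2t)^2\le18t^4 .$$

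The Paley–Zygmund inequality gives $\Pr(|n|\ge t)\ge1/18$. For $s\ge t$, it follows that $\sum_j\varsigma_j^2\ge T/9$. By (11), $\lambda_{\max}\le e^{-T/36}$ for one segment.

Raising both bounds to the power $s^{D-1}$ proves the lemma. ∎
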